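\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=25mm]{geometry}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{dfn}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\res}{\mathbin{\llcorner}}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\FV}{FV}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\sign}{sign}

\title[Integer singularities of arbitrary codimension]{The strong and weak $L^p$-closure of forms with integer singularities of arbitrary codimension}
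\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the $L^p$-closure of the $k$-forms on an $n$-dimensional ball that are smooth away from integer polyhedral singularities of codimension $k+1$, for all $1\le k\le n-1$ and $p\in[1,+\infty)$. The strong closure and the weak sequential closure both consist of the forms with integer fluxes. A form belongs to this class exactly when its singularities bound an integer rectifiable current of finite mass, and this mass obeys a linear bound. To obtain the bound we answer an old question on currents: the least mass of an integral filling of an integral cycle in $\R^n$ is at most $C(n)$ times the least mass of a real filling.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Notation and conventions}
We fix integers $n\ge2$ and $1\le k\le n-1$, and we put $m:=n-k$. We write $Q:=(0,1)^n$. The letter $D$ stands for an open subset of $\R^n$ which is bi-Lipschitz equivalent to $Q$, for instance a ball, and $U,V$ stand for bounded open sets. Unless stated otherwise, $C$ is a constant depending only on $n$.

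For currents we follow \cite{Fed}; the mass is denoted by $\M$. Integer rectifiable currents in an open set need not have compact support. An $l$-form $G$ whose coefficients are Radon measures defines the $(n-l)$-current
\[
T_G(\omega):=\int G\wedge\omega,\qquad\text{which satisfies }\ \partial T_G=(-1)^{l+1}T_{dG}.
\]
Every current of finite mass is of this form. We put $\M(G):=\M(T_G)$, and we call $G$ integer rectifiable if $T_G$ is.

A \emph{coordinate $l$-cube} with direction $I\subset\{1,\dots,n\}$, $|I|=l$, is a set $x+[0,r]^I$ oriented by $dx_I$. We identify it with its current of integration. Let $F$ be a $k$-form in $L^1(U)$ and let $\Gamma$ be a compactly supported $k$-current of finite mass. The \emph{flux of $F$ through $\Gamma+z$} is
\[
F_\Gamma(z):=\int\langle F(y+z),\vec\Gamma(y)\rangle\,d\|\Gamma\|(y).
\]
By Fubini's theorem it is defined for a.e.\ $z$ in the open set $U_\Gamma:=\{z:\spt\Gamma+z\subset U\}$.

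\subsection{Aim of the paper and related literature}
Caniato \cite{Can} proved that a $2$-form in $L^p(B^3)$ is a strong limit of forms with finitely many integer singularities if and only if its flux through almost every cube is an integer. A statement of this kind had been announced by Kessel and Rivi\`ere \cite{KR}, who regard such forms as curvatures of singular $U(1)$-bundles. It is also shown in \cite{Can} that the singularities can be joined by a mass-minimizing integer $1$-current, in the manner of \cite{BCL}. Caniato and Gaia \cite{CG} extended these results to $(n-1)$-forms on $D\subset\R^n$. They also proved that the class is weakly sequentially closed when $p>1$, extending the three-dimensional work of Petrache and Rivi\`ere \cite{PR}.

All these results concern point singularities. The curvature of a $U(1)$-bundle in dimension $n\ge4$ is singular along sets of dimension $n-3$, and so it is not covered. (For $L^2$ weak connections with non-abelian structure group, approximation away from polyhedral sets of codimension five is studied in \cite{PR2}.) Our aim is to prove the whole theory for forms of every degree and for every $p\ge1$.

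The main obstacle concerns the connecting current. The construction in \cite{Can} uses the fact that real and integral fillings of an integral $0$-cycle have the same least mass. The same holds for fillings of codimension one \cite{Fed74}. It fails for curves in $\R^4$, by an example of L.~C.~Young \cite{LCY}; see also \cite{Mor,Wh84}. Whether the ratio of the two least masses is bounded is a classical question \cite[Problem 1.13]{Open}. R.~Young \cite{You} proved that $\FV(T)\le c(\nu,n)\FV(\nu T)$, where $\FV$ is the least mass of an integral filling. He pointed out that the behaviour for large $\nu$, and with it the comparison with real fillings, remained unknown. More recently, Alberti and Marchese \cite[Section 5]{AM} related the question to the lifting of flat chains from $\R/\Z$ to $\R$, which they obtained in dimensions $0,1,n-1,n$. We show that the ratio is bounded in all dimensions.

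\subsection{Statement of the main results}
Let $p\in[1,+\infty)$.

\begin{dfn}\label{D1}
A $k$-form $F\in L^p(U)$ has \textbf{integer fluxes} if, for every coordinate $(k+1)$-cube $\tau$, we have $F_{\partial\tau}(z)\in\Z$ for a.e.\ $z\in U_\tau$. These forms make up the class $\Omega^k_{p,\Z}(U)$.
\end{dfn}

\begin{dfn}\label{D2}
A $k$-form $F\in L^p(U)$ has \textbf{integer polyhedral singularities} if it is smooth outside a finite union $\Sigma$ of closed $(m-1)$-simplices, and $\partial T_F$ is the restriction to $U$ of an integer polyhedral chain supported in $\Sigma$. These forms make up the class $\Omega^k_{p,R}(U)$.
\end{dfn}

\begin{thm}\label{T1}
For a $k$-form $F\in L^p(D)$ the following are equivalent:
\begin{enumerate}
\item $F\in\Omega^k_{p,\Z}(D)$;
\item $F$ is the strong $L^p$-limit of a sequence in $\Omega^k_{p,R}(D)$;
\item $F$ is the weak $L^p$-limit of a sequence in $\Omega^k_{p,\Z}(D)$;
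\item $\partial T_F=\partial L$ for an integer rectifiable $m$-current $L$ in $D$ of finite mass.
\end{enumerate}
If $p\ge(k+1)/k$, these conditions hold if and only if $dF=0$.
\end{thm}

\begin{rem}
For $k=n-1$, the papers \cite{Can,CG} ask for integrality for every centre and a.e.\ side length (up to a factor $2\pi$ in \cite{Can}). This implies Definition \ref{D1}, by Fubini's theorem and Lemma \ref{Lcont} below. So Theorem \ref{T1} contains \cite[Theorem 1.1]{Can}, which is the case $(n,k)=(3,2)$. Even for $k=n-1$, the implication $(3)\Rightarrow(1)$ at $p=1$ is not covered by \cite{CG}.

The exponent $(k+1)/k$ is sharp. Indeed, the pull-back of the normalized volume form of $S^k$ under $(x',x'')\mapsto x'/|x'|$, with $x'\in\R^{k+1}$, is not closed and belongs to $\Omega^k_{p,R}(B^n)$ for every smaller $p$.
\end{rem}

Condition (4) has a quantitative version, which extends \cite[Theorem 1.2]{Can}. Put
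\[
N(F):=\sup\Big\{\int_DF\wedge d\varphi\ :\ \varphi\in C_c^\infty(D;\Lambda^{m-1}),\ d\varphi\text{ has comass at most }1\Big\}\le C\|F\|_{L^1(D)}.
\]

\begin{thm}\label{T2}
Let $F\in\Omega^k_{1,\Z}(D)$. Then $T_F=Z+L$, where $\partial Z=0$ and $L$ has least mass among the integer rectifiable currents with boundary $\partial T_F$. Moreover
\[
N(F)\le\M(L)\le C_D\,N(F),
\]
where $C_D$ depends only on $n$ and on the bi-Lipschitz constant of $D$.
\end{thm}

The comparison between real and integral fillings reads as follows.

\begin{thm}\label{T3}
Let $R$ be a compactly supported normal $m$-current in $\R^n$ whose boundary is an integral current. Then there is a compactly supported integral $m$-current $S$ with
\[
\partial S=\partial R,\qquad \M(S)\le C(n)\,\M(R).
\]
In particular, $\FV(T)\le C(n)\,\nu^{-1}\FV(\nu T)$ for every compactly supported integral $(m-1)$-boundary $T$ and every integer $\nu\ge1$.
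\end{thm}

By L.~C.~Young's example one cannot take $C(n)=1$ when $n\ge4$. We do not determine the best constant.

In Section 2 we show that integrality passes from cubes to arbitrary boundaries, and we deduce weak closedness. In Section 3 we build the approximating forms. As in \cite{Can,Wh99} we average over the translations of a grid, but we replace the extensions into the single cubes by one convolution formula.

Section 4 is the core of the paper. There we lift a lattice cocycle $a$ with values in $\R/\Z$ to a real cocycle of comparable mass. Correcting an arbitrary lift scale by scale loses a logarithm, as in \cite{You}. We avoid the loss by lifting $2a$ with an \emph{odd} rounding function. Defects then arise only where $a$ branches, and a concavity argument shows that branching is summable over all scales. What remains is a cocycle modulo $2$, to which we apply R.~Young's theorem. Section 5 contains the proofs of the three theorems.

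\section{Basics on forms with integer fluxes}

We shall use the deformation theorem \cite[4.2.9]{Fed} in the following form. If $S$ is a compactly supported integral current and $\eps>0$, then $S=P+S'+\partial S''$. Here $P$ is an integer combination of cells of the grid $\eps\Z^n$ within distance $C\eps$ of $\spt S$, the currents $S',S''$ are integral with compact support, and
\begin{equation}\label{def}
\M(\partial P)\le C\M(\partial S),\qquad\M(S')\le C\eps\M(\partial S),\qquad\M(S'')\le C\eps\M(S).
\end{equation}

For compact $K\subset U_\Gamma$, Fubini's theorem gives
\begin{equation}\label{fub}
\|F_\Gamma\|_{L^1(K)}\le C\M(\Gamma)\|F\|_{L^1(K+\spt\Gamma)}.
\end{equation}
Hence $\Omega^k_{p,\Z}(U)$ is strongly closed. By subdividing cubes we also see that having integer fluxes is a local property.

\begin{lem}\label{Lcont}
Let $F\in L^1(U)$ be a $k$-form, and let $K,K'$ be compact sets with $K+K'\subset U$. If $\Gamma_j\rightharpoonup\Gamma$, with $\spt\Gamma_j\subset K'$ and $\sup_j\M(\Gamma_j)<\infty$, then $F_{\Gamma_j}\to F_\Gamma$ in $L^1(K)$.
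\end{lem}
\begin{proof}
For smooth $F$ the convergence is pointwise and bounded. The general case follows by density and \eqref{fub}.
\end{proof}

\begin{lem}\label{Lbdry}
Let $F\in\Omega^k_{1,\Z}(U)$ and let $S$ be a compactly supported integral $(k+1)$-current. Then $F_{\partial S}(z)\in\Z$ for a.e.\ $z\in U_S$.
\end{lem}
\begin{proof}
Let $K\subset U_S$ be compact and let $P_\eps$ be the chain given by the deformation theorem. For small $\eps$ the function $F_{\partial P_\eps}$ is integer valued a.e.\ on $K$. By \eqref{def}, $\partial P_\eps\rightharpoonup\partial S$ with bounded masses. Now apply Lemma \ref{Lcont}.
\end{proof}

\begin{lem}\label{Lpull}
Let $F\in\Omega^k_{p,\Z}(U)$ and let $h:V\to\R^n$ be Lipschitz. Then $(h+z)^*F\in\Omega^k_{p,\Z}(V)$ for a.e.\ $z$ such that $\overline{h(V)}+z\subset U$. If $h$ is a bi-Lipschitz map onto $U$, then $h^*F\in\Omega^k_{p,\Z}(V)$.
\end{lem}
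\begin{proof}
By Fubini's theorem, $(h+z)^*F\in L^p(V)$ for a.e.\ such $z$. Fix a coordinate $(k+1)$-cube $\tau$. For a.e.\ $x\in V_\tau$, the map $h$ is differentiable $\cH^k$-a.e.\ on $\partial\tau+x$. For these $x$,
\[
\big((h+z)^*F\big)_{\partial\tau}(x)=F_{\partial h_\#(\tau+x)}(z)\qquad\text{for a.e.\ }z.
\]
Indeed, this holds for smooth $F$, and both sides, as $L^1$ functions of $z$, depend continuously on $F\in L^1$. The right-hand side is an integer for a.e.\ $z$, by Lemma \ref{Lbdry}. Exchanging the order of $x$ and $z$, we obtain the first claim for all cubes with rational vertices. Lemma \ref{Lcont} extends it to all cubes.

If $h$ is bi-Lipschitz and $V'\Subset V$, then $(h+z)^*F\to h^*F$ in $L^p(V')$ as $z\to0$. This gives the second claim.
\end{proof}

\begin{lem}\label{Lrect}
Let $F\in L^p(U)$ be a $k$-form. Suppose that $F\in\Omega^k_{p,R}(U)$, or that $\partial T_F=\partial L$ for an integer rectifiable $L$ of finite mass. Then $F\in\Omega^k_{p,\Z}(U)$.
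\end{lem}
\begin{proof}
For a form $G$ with measure coefficients, the convolution $G_\Gamma$ makes sense as a distribution on $U_\Gamma$. Mollification and Stokes' theorem give $G_{\partial\tau}=(dG)_\tau$ on $U_\tau$.

Let $\Lambda$ be an integer rectifiable $l$-form, carried by a rectifiable set $Y$, and let $\sigma$ be a coordinate $l$-cube with direction $I$. The coefficient of $dx_I$ in $\Lambda$ is $\vartheta J\,\cH^{n-l}\res Y$, where $\vartheta$ is integer valued and $J$ is the Jacobian of the projection of $Y$ to $\R^{I^c}$. By the area formula, $\Lambda_\sigma$ is the integer valued function $z\mapsto\sum_{y\in Y\cap(\sigma+z)}\vartheta(y)$.

In the first case we apply this to $\Lambda=dF$ and $\sigma=\tau$. In the second case we write $L=T_\Lambda$, note that $F_{\partial\tau}=\Lambda_{\partial\tau}$, and apply it to the faces of $\tau$.
\end{proof}

The next proof uses an averaging lemma of the kind found in kinetic theory \cite{GLPS}.

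\begin{prop}\label{Pweak}
If $F_j\in\Omega^k_{1,\Z}(U)$ and $F_j\rightharpoonup F$ weakly in $L^1(U)$, then $F\in\Omega^k_{1,\Z}(U)$.
\end{prop}
\begin{proof}
For a function $u\in L^1(U)$, extended by zero, and for $w=(w_1,\dots,w_k)\in(\R^n)^k$, put
\[
Au(z,w):=\int_{[0,1]^k}u\Big(z+\sum_it_iw_i\Big)\,dt.
\]
Let $\mathcal W\subset(\R^n)^k$ be a ball. Then $A$ is bounded from $L^1(U)$ to $L^1(\R^n\times\mathcal W)$, and all the functions $Au$ vanish outside one bounded subset of $\R^n\times\mathcal W$. By Plancherel's theorem,
\[
\|Au\|^2_{L^2(\R^n\times\mathcal W)}=C\int|\hat u(\xi)|^2\int_{\mathcal W}\prod_i\Big|\frac{\sin(w_i\cdot\xi/2)}{w_i\cdot\xi/2}\Big|^2dw\,d\xi\le C_{\mathcal W}\int\frac{|\hat u(\xi)|^2}{1+|\xi|}\,d\xi .
\]
Thus $A$ is compact on $L^2(U)$. A weakly convergent sequence $u_j\rightharpoonup u$ in $L^1(U)$ is equi-integrable. So, for every $\eta>0$, it lies within $L^1$-distance $\eta$ of a bounded subset of $L^2(U)$. It follows that $\{Au_j\}$ is totally bounded in $L^1$, and hence that $Au_j\to Au$ strongly in $L^1(\R^n\times\mathcal W)$.

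For a linear map $W:\R^{k+1}\to\R^n$ with columns $w_0,\dots,w_k$, let $S_W:=W_\#[0,1]^{k+1}$. Up to a translation, any coordinate $(k+1)$-cube is $\tau=S_{W_0}$ for some $W_0$. Fix a compact set $K\subset U_\tau$ and a small neighbourhood $\mathcal N$ of $W_0$. The flux $F_{\partial S_W}(z)$ is a finite sum of terms
\[
\pm(\text{a minor of }W)\cdot(AF_I)\big(z+ew_l,(w_i)_{i\ne l}\big),\qquad e\in\{0,1\}.
\]
Therefore $(F_j)_{\partial S_W}(z)\to F_{\partial S_W}(z)$ in $L^1(K\times\mathcal N)$. By Lemma \ref{Lbdry}, the limit is integer valued on $K$ for a.e.\ $W\in\mathcal N$. Let $W\to W_0$ along such maps and use Lemma \ref{Lcont}.
\end{proof}

\section{Approximation on the cubic decompositions}

An \emph{$l$-cochain} on a cubical grid is a function on the oriented $l$-cells, with values in an abelian group, which changes sign with the orientation. We extend it additively to unions of cells. Its coboundary is $\delta f(\tau):=f(\partial\tau)$, and $f$ is a \emph{cocycle} if $\delta f=0$. We put $\|f\|:=\sum_\sigma|f(\sigma)|$, each cell being counted once.

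Let $\cK_\eps$ be the grid with vertices $\eps(\Z+\frac12)^n$. An $l$-cell $\sigma$ of $\cK_\eps$ with direction $I$ and centre $c_\sigma$ has the dual cell $\sigma^*:=c_\sigma+[-\eps/2,\eps/2]^{I^c}$, which is a cell of the grid $\eps\Z^n$. To a real $l$-cochain $f$ we associate the $l$-form
\[
[f]:=\sum_\sigma f(\sigma)\,dx_{I(\sigma)}\,\cH^{n-l}\res\sigma^* .
\]
Then
\begin{equation}\label{dual}
d[f]=[\delta f],\qquad\M([f])=\eps^{n-l}\|f\|.
\end{equation}
The first identity is clear for $n=1$, and it follows in general by taking products. The currents $T_{[f]}$, with $f$ integer valued and finitely supported, are exactly the integer cellular chains of $\eps\Z^n$.

\begin{prop}\label{Papprox}
Let $F\in\Omega^k_{p,\Z}(U)$ and $V\Subset U$.
\begin{enumerate}
\item If $p\ge(k+1)/k$, then $dF=0$ in $U$.
\item If $p<(k+1)/k$, there are forms $F_\eps\in\Omega^k_{p,R}(V)$ converging to $F$ in $L^p(V)$ as $\eps\to0$. Moreover, $dF_\eps=[t_\eps]$ in $V$ for a finitely supported integer cochain $t_\eps$ on $\cK_\eps$.
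\end{enumerate}
\end{prop}
\begin{proof}
In this proof the constants may depend on $p$. Extend $F$ by zero. Fix $\rho\in C_c^\infty(\R^n)$ with $\rho\ge0$ and $\sum_{v\in\Z^n}\rho(\cdot-v)=1$, so that $\int\rho=1$. Put $\rho_\eps:=\eps^{-n}\rho(\cdot/\eps)$. For $z\in(-\eps/2,\eps/2)^n$ define
\[
f_z(\sigma):=F_\sigma(z),\qquad t_z:=\delta f_z,\qquad G_z:=[f_z]*\rho_\eps .
\]
For small $\eps$ and a.e.\ $z$, the cochain $t_z$ is integer valued on all cells in a fixed neighbourhood of $\overline V$. Let $\omega(\eps):=\sup_{|h|\le C\eps}\|F(\cdot+h)-F\|^p_{L^p(\R^n)}$, which tends to $0$ with $\eps$.

\emph{Choice of the translation.} The coefficient of $dx_I$ in $G_z(x)$ is
\[
\sum_{I(\sigma)=I}w_\sigma(x)\fint_{\sigma+z}F_I\,d\cH^k,\qquad w_\sigma(x):=\eps^k\int_{\sigma^*}\rho_\eps(x-y)\,d\cH^m(y).
\]
The functions $w_\sigma$ with $I(\sigma)=I$ form a partition of unity, and $w_\sigma$ vanishes outside $B_{C\eps}(c_\sigma)$. By Jensen's inequality,
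\[
\fint|G_z(x)-F(x)|^p\,dz\le C\fint_{|h|\le C\eps}|F(x+h)-F(x)|^p\,dh .
\]
Next, pair the opposite faces of a $(k+1)$-cell $\tau$. This writes $t_z(\tau)$ as a signed sum of $k+1$ integrals of differences $F_I(\cdot+\eps e_i)-F_I$ over faces of $\tau+z$. By Jensen's inequality and Fubini's theorem, $\fint\sum_\tau|t_z(\tau)|^p\,dz\le C\eps^{kp-n}\omega(\eps)$. So we can fix $z$, which we drop from the notation, such that $t$ is integer valued near $\overline V$ and
\begin{equation}\label{choice}
\|G-F\|_{L^p}^p+\eps^{n-kp}\sum_\tau|t(\tau)|^p\le C\omega(\eps).
\end{equation}

\emph{Proof of (1).} We have $dG=[t]*\rho_\eps$, and $|t|\le|t|^p$ near $\overline V$. Since $kp\ge k+1$, for small $\eps$ we get
\[
\|dG\|_{L^1(V)}\le C\eps^{n-k-1}\sum_\tau|t(\tau)|^p\le C\omega(\eps).
\]
Hence $dF=0$ in every $V\Subset U$.

\emph{Proof of (2).} The vector field $X(x):=x\int_1^\infty\rho(sx)s^{n-1}\,ds$ has compact support and is smooth away from $0$. It satisfies $|X(x)|\le C|x|^{1-n}$ and $\Div X=\delta_0-\rho$. Put $X^\eps:=\eps^{1-n}X(\cdot/\eps)$ and
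\[
G':=\sum_{i=1}^nX_i^\eps*\iota_{e_i}[t].
\]
Since $d\iota_{e_i}+\iota_{e_i}d=\partial_i$ and $d[t]=0$, we have $dG'=[t]-[t]*\rho_\eps$. So $F_\eps:=G+G'$ satisfies $dF_\eps=[t]$. It is smooth outside the dual cells $\tau^*$ with $t(\tau)\neq0$.

Write $G'=\sum_\tau t(\tau)G'_\tau$. The form $G'_\tau$ vanishes outside $B_{C\eps}(c_\tau)$. If $r(x)$ denotes the distance from $x$ to the $(m-1)$-plane containing $\tau^*$, then
\[
|G'_\tau(x)|\le C\int_{\tau^*}|x-y|^{1-n}\,d\cH^{m-1}(y)\le Cr(x)^{-k}.
\]
This plane has codimension $k+1>kp$, so $\|G'_\tau\|_{L^p}^p\le C\eps^{n-kp}$. The supports have bounded overlap, and \eqref{choice} gives $\|G'\|_{L^p}^p\le C\omega(\eps)$. Finally, let $t_\eps$ be the restriction of $t$ to the cells whose duals meet $V$.
\end{proof}

\section{Lifting of cocycles with values in $\R/\Z$}

In this section all cochains live on the unit grid $\Z^n$ and have finite support. Let $\T:=\R/\Z$. For $x\in\T$ we write $|x|$ for the distance from $x$ to $0$.

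\begin{thm}\label{Tlift}
For every $\T$-valued $k$-cocycle $a$ there is a real $k$-cocycle $\tilde a$ with $\tilde a\equiv a\pmod\Z$ and $\|\tilde a\|\le C\|a\|$.
\end{thm}

We use the case $\nu=2$ of the following result. It is stated in \cite{You} for cellular $m$-cycles, which correspond to $k$-cocycles through $\sigma\mapsto\sigma^*$.

\begin{thm}[R.~Young {\cite[Theorem 1.2]{You}}]\label{TY}
For every integer $\nu\ge2$ there is a constant $c(\nu,n)$ with the following property. Every $k$-cocycle $a$ with values in $\Z/\nu\Z$ is the reduction of an integer $k$-cocycle $r$ with $\|r\|\le c(\nu,n)\|a\|$. Here the norm of a residue class is the least absolute value of its elements.
\end{thm}

Applying Theorem \ref{Tlift} to $a/\nu$ shows, in turn, that $c(\nu,n)$ can be taken independent of $\nu$.

\subsection{A measure of branching}
For $x,y\in\T$ put
\[
\psi(x):=|x|(1-|x|),\qquad\Delta(x,y):=\psi(x)+\psi(y)-\psi(x+y).
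\]
Then $|x|/2\le\psi(x)\le|x|$. Represent $x$ and $y$ in $[0,1)$. We find $\Delta(x,y)=2xy$ if $x+y\le1$, and $\Delta(x,y)=2(1-x)(1-y)$ otherwise. In both cases
\begin{equation}\label{conc}
\Delta(x,y)\ge2|x||y|.
\end{equation}
In particular $\psi$ is subadditive. Let $c:=1/(16n)$. For a finite family $X$ of elements of $\T$, with repetitions allowed, define
\[
\mu(X):=\max\Big\{c,\ \max_{x\in X}\psi(x)\Big\},\qquad\phi(X):=\sum_{x\in X}\psi(x)-2\mu(X),\qquad\Phi(X):=\max\{\phi(X),0\}.
\]
We shall apply $\Phi$ to the fluxes through the faces of a box. It vanishes if all of them are small, and also if the flux enters through one face and leaves through one other.

\begin{lem}\label{LPhi}
\leavevmode
\begin{enumerate}
\item If $X'$ is obtained from $X$ by replacing an entry $x+y$ with the two entries $x$ and $y$, then $\Phi(X')\le\Phi(X)+C\Delta(x,y)$.
\item Let $X=X_1\sqcup X_2$, where $X_1$ has sum $-s$ and $X_2$ has sum $s$. Put $Y_1:=X_1\sqcup\{s\}$ and $Y_2:=X_2\sqcup\{-s\}$. Then $\Phi(Y_1)+\Phi(Y_2)\le\Phi(X)$.
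\end{enumerate}
\end{lem}
\begin{proof}
(1) We have $\phi(X')-\phi(X)=\Delta(x,y)+2(\mu(X)-\mu(X'))$. Assume that $|y|\le|x|$. If $\mu(X)>\mu(X')$, then $\mu(X)=\psi(x+y)>c$, and so $2|x|>c$. By \eqref{conc},
\[
\mu(X)-\mu(X')\le\psi(x+y)-\psi(x)\le|y|\le\Delta(x,y)/c .
\]

(2) It suffices to bound $\phi(Y_1)+\phi(Y_2)$, $\phi(Y_1)$ and $\phi(Y_2)$ by $\phi(X)$. One of the numbers $\mu(Y_1),\mu(Y_2)$ is at least $\mu(X)$, and both are at least $\psi(s)$. This gives the first bound.

By symmetry it remains to treat $\phi(Y_1)$. If $\mu(Y_1)\ge\mu(X)$, the bound follows from $\psi(s)\le\sum_{X_2}\psi$. Otherwise $\mu(X)=\psi(x)$ for some $x\in X_2$, and
\[
\sum_{X_2}\psi\ge\psi(x)+\psi(s-x)\ge2\mu(X)-\psi(s).
\]
Since $\mu(Y_1)\ge\psi(s)$, we conclude that $\phi(X)\ge\sum_{X_1}\psi-\psi(s)\ge\phi(Y_1)$.
\end{proof}

\subsection{Summation over the scales}
Let $a$ be a $\T$-valued $k$-cocycle. For a $(k+1)$-dimensional lattice box $\tau$, let $X(\tau)$ be the family of the values of $a$ on the $2(k+1)$ faces of $\tau$, with the boundary orientation. Its sum is zero. For a lattice $k$-cube $\sigma$ of side $2$, let
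\[
\Delta(\sigma):=\sum_{\sigma'\subset\sigma}\psi(a(\sigma'))-\psi(a(\sigma))\ge0,
\]
where $\sigma'$ ranges over the $2^k$ unit $k$-cells of $\sigma$. We define the mass, the branching and the loss of $a$ by
\[
\Psi(a):=\sum_{\text{unit $k$-cells }\sigma}\psi(a(\sigma)),\qquad
\cB(a):=\sum_{\text{unit $(k+1)$-cells }\tau}\Phi(X(\tau)),\qquad
\cL(a):=\sum_{\text{$k$-cubes $\sigma$ of side }2}\Delta(\sigma).
\]
Note that $\cB(a)\le2n\Psi(a)\le2n\|a\|$.

For $u\in\{0,1\}^n$, define the coarsening of a cochain $f$ by $(P_uf)(\sigma):=f(2\sigma+u)$. It commutes with $\delta$. As $u$ and the unit cell $\sigma$ vary, $2\sigma+u$ runs exactly once through the lattice cubes of side $2$.

\begin{lem}\label{Lstep}
If $u$ is uniformly distributed in $\{0,1\}^n$, then
\[
2^m\,\E\Psi(P_ua)=\Psi(a)-2^{-k}\cL(a),\qquad\cB(a)\le2^{m-1}\,\E\cB(P_ua)+C\cL(a).
\]
\end{lem}
\begin{proof}
Each unit $k$-cell lies in $2^k$ lattice $k$-cubes of side $2$. So $\cL(a)=2^k\Psi(a)-\sum_u\Psi(P_ua)$, which is the first claim.

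Suppose that a $(k+1)$-box $\tau$ is bisected into $\tau_1$ and $\tau_2$. Then $2k$ of its faces $\sigma$ are bisected into halves $\sigma_1,\sigma_2$. We apply Lemma \ref{LPhi}(1) to each of these faces, and then Lemma \ref{LPhi}(2). This gives
\[
\Phi(X(\tau_1))+\Phi(X(\tau_2))\le\Phi(X(\tau))+C\sum_\sigma\Delta(a(\sigma_1),a(\sigma_2)).
\]
Now let $\tau$ be a lattice $(k+1)$-cube of side $2$. Bisect it in its $k+1$ directions, in increasing order, until only unit cells remain. Every face that gets bisected lies in one of the $3(k+1)$ \emph{sections} of $\tau$, by which we mean its faces and the middle $k$-cubes parallel to them. The bisections occurring in a section $\sigma$ are among the successive bisections that cut $\sigma$ into unit cells, in the same order of directions. Each of them occurs at most twice. The terms $\Delta(\cdot,\cdot)$ of all these successive bisections are nonnegative and add up to $\Delta(\sigma)$. Hence
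\[
\sum_{\text{unit cells }\tau'\subset\tau}\Phi(X(\tau'))\le\Phi(X(\tau))+C\sum_{\text{sections $\sigma$ of }\tau}\Delta(\sigma).
\]
Sum over all $\tau$. Each unit $(k+1)$-cell is counted $2^{k+1}$ times, and each $\sigma$ at most $3m$ times. We obtain $2^{k+1}\cB(a)\le\sum_u\cB(P_ua)+C\cL(a)$, which is the second claim.
\end{proof}

The gain lies in the factor $2^{m-1}$ in place of $2^m$. Let $u_0,u_1,\dots$ be independent and uniformly distributed in $\{0,1\}^n$. Put $a_0:=a$ and $a_{j+1}:=P_{u_j}a_j$.

\begin{prop}\label{Psum}
We have $\displaystyle\sum_{j\ge0}2^{jm}\,\E\big(\cB(a_j)+\cL(a_j)\big)\le C\|a\|$.
\end{prop}
\begin{proof}
Let $\Psi_j,\cB_j,\cL_j$ be $2^{jm}$ times the expectations of $\Psi(a_j),\cB(a_j),\cL(a_j)$. By Lemma \ref{Lstep},
\[
\Psi_{j+1}=\Psi_j-2^{-k}\cL_j,\qquad\cB_j\le\tfrac12\cB_{j+1}+C\cL_j .
\]
The first relation gives $\sum_j\cL_j\le2^k\|a\|$ and $\cB_j\le2n\Psi_j\le2n\|a\|$. Summing the second over $j<J$ gives
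\[
\sum_{j<J}\cB_j\le\cB_J+2C\sum_j\cL_j,
\]
and the right-hand side is at most a dimensional multiple of $\|a\|$, uniformly in $J$.
\end{proof}

\subsection{Odd rounding}
Let $\theta$ be uniformly distributed in $[\frac18,\frac14]$ and independent of the $u_j$. For $x\in[-\frac12,\frac12]$ put
\[
g(x):=\begin{cases}2x&\text{if }|x|\le\theta,\\2x-\sign x&\text{if }|x|>\theta.\end{cases}
\]
Since $g(\pm\frac12)=0$, this defines an odd function $g:\T\to[-1,1]$. It satisfies $g(x)\equiv2x\pmod\Z$ and $|g(x)|\le8|x|$. Away from the two points $\pm\theta$ it is locally affine with slope $2$. The factor $2$ is needed here, because no odd function can lift the element $\frac12\in\T$ itself. Averaging over the position of a jump is also the idea behind the $BV$ lifting of \cite{DI}.

\begin{lem}\label{Lround}
Let $X=\{x_1,\dots,x_r\}$ be a family in $\T$ with sum $s$. Then
\begin{equation}\label{round1}
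\E_\theta\Big|\sum_ig(x_i)-g(s)\Big|\le C\Big(\sum_i\psi(x_i)-\psi(s)\Big).
\end{equation}
If $s=0$ and $r\le2n$, then also
\begin{equation}\label{round2}
\E_\theta\Big|\sum_ig(x_i)\Big|\le C\Phi(X).
\end{equation}
\end{lem}
\begin{proof}
By telescoping, it suffices to prove \eqref{round1} for two elements $x,y$ with $|y|\le|x|$. The error $e:=g(x)+g(y)-g(x+y)$ satisfies $|e|\le3$, and it vanishes if $|x|<\frac1{16}$. Suppose that $|x|\ge\frac1{16}$, and represent $y$ in $[-\frac12,\frac12]$. We have $g(y)=2y$ unless $\theta<|y|$. We have $g(x+y)=g(x)+2y$ unless $\theta$ belongs to $\{|x+\lambda y|:0\le\lambda\le1\}$, which is an interval of length at most $|y|$. So $e\ne0$ with probability at most $16|y|$. By \eqref{conc}, $\E_\theta|e|\le48|y|\le384\,\Delta(x,y)$.

For \eqref{round2}, let $\psi(x_1)$ be the largest of the $\psi(x_i)$. If $\psi(x_1)\le c$, then $|x_i|\le1/(8n)$ for all $i$. The representatives of the $x_i$ in $[-\frac12,\frac12]$ then add up to an integer of absolute value at most $\frac14$, that is, to $0$. So $\sum_ig(x_i)=0$. If $\psi(x_1)>c$, apply \eqref{round1} to $x_2,\dots,x_r$, whose sum is $-x_1$. As $g$ is odd, we get
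\[
\E_\theta\Big|\sum_ig(x_i)\Big|\le C\Big(\sum_i\psi(x_i)-2\psi(x_1)\Big)=C\Phi(X).\qedhere
\]
\end{proof}

To pass from a coarse scale back to a fine one, we need linear operators $\cI_u$ and $H_u$ on real cochains, of degrees $0$ and $-1$. They preserve integer cochains and, for $k$-cochains $f$ and $(k+1)$-cochains $t$, they satisfy
\begin{equation}\label{homot}
\delta\cI_u=\cI_u\delta,\qquad\mathrm{id}-\cI_uP_u=\delta H_u+H_u\delta,\qquad\|\cI_uf\|=2^m\|f\|,\qquad\|H_ut\|\le C\|t\|.
\end{equation}
By a translation it suffices to define them for $u=0$. In dimension one, put
\begin{gather*}
\cI f(2v)=\cI f(2v+1)=f(v),\qquad\cI f([2v,2v+1])=0,\qquad\cI f([2v+1,2v+2])=f([v,v+1]),\\
Hf(2v)=0,\qquad Hf(2v+1)=f([2v,2v+1]).
\end{gather*}
The two identities in \eqref{homot} are then immediate. The cochain complex of $\Z^n$ is the $n$-fold tensor power of that of $\Z$, and $P_0=P^{\otimes n}$. So we may take $\cI_0:=\cI^{\otimes n}$ and $H_0:=\sum_{i=1}^n(\cI P)^{\otimes(i-1)}\otimes H\otimes\mathrm{id}^{\otimes(n-i)}$, with the usual sign rule. The norm relations follow by inspection.

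\begin{proof}[Proof of Theorem \ref{Tlift}]
\emph{Step 1: a lift of $2a$.} Since $g$ is odd, $b_j:=g\circ a_j$ is a real cochain, and $b_j\equiv2a_j\pmod\Z$. Therefore the cochains
\[
t_j:=\delta b_j,\qquad s_j:=P_{u_j}b_j-b_{j+1}
\]
are integer valued. By \eqref{round2}, $\E_\theta\|t_j\|\le C\cB(a_j)$. By \eqref{round1}, $\E_\theta\|s_j\|\le C\cL(a_j)$. So Proposition \ref{Psum} yields
\begin{equation}\label{cost}
\E\sum_{j\ge0}2^{jm}\big(\|t_j\|+\|s_j\|\big)\le C\|a\|.
\end{equation}

We have $a_J(\sigma)=a(2^J\sigma+w)$, where $w=\sum_{j<J}2^ju_j$ is uniformly distributed in $\{0,\dots,2^J-1\}^n$. Since $k<n$, each cube $2^J\sigma+w$ lies in a hyperplane $\{x_i=w_i+2^Jv\}$ with $v\in\Z$. The probability that one of these hyperplanes meets the support of $a$ tends to $0$ as $J\to\infty$. Fix $J$ such that $a_J\neq0$ with probability less than $\frac12$. By Markov's inequality there is an outcome for which $a_J=0$ and the sum in \eqref{cost} is at most $2C\|a\|$. We fix this outcome.

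By \eqref{homot},
\[
b_j-\cI_{u_j}b_{j+1}=\delta H_{u_j}b_j+H_{u_j}t_j+\cI_{u_j}s_j .
\]
Apply $\cI^{(j)}:=\cI_{u_0}\cdots\cI_{u_{j-1}}$ and sum over $j<J$. Since $b_J=0$, we find that $b:=b_0-\ell$ is a coboundary, where
\[
\ell:=\sum_{j<J}\cI^{(j)}\big(H_{u_j}t_j+\cI_{u_j}s_j\big).
\]
The cochain $\ell$ is integer valued, and $\|\ell\|\le C\sum_j2^{jm}(\|t_j\|+\|s_j\|)\le C\|a\|$. Thus $b$ is a real cocycle with $b\equiv2a\pmod\Z$ and $\|b\|\le C\|a\|$.

\emph{Step 2: the remainder modulo $2$.} The $\T$-valued cocycle $a-b/2$ takes its values in $\{0,\frac12\}$. It is nonzero on at most $2\|a\|+\|b\|$ cells. By Theorem \ref{TY} with $\nu=2$, there is an integer cocycle $r$ with $r/2\equiv a-b/2\pmod\Z$ and $\|r\|\le C\|a\|$. We take $\tilde a:=(b+r)/2$.
\end{proof}

\subsection{Cocycles on a cube}
To use Theorem \ref{Tlift} in a bounded domain we need an extension lemma.

\begin{lem}\label{Lext}
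Let $N\ge1$, and let $a$ be a $\T$-valued $k$-cocycle on the cells of $[0,N]^n$. Then $a$ extends to a finitely supported cocycle on $\Z^n$ of norm at most $C\|a\|$.
\end{lem}
\begin{proof}
We first claim that a $k$-cocycle $\alpha$ on a $d$-dimensional lattice cube with $M$ vertices per side is of the form $\delta\beta$, with $\|\beta\|\le dM\|\alpha\|$. For $d=0$ there is nothing to prove, since $k\ge1$. For $d\ge1$, choose a slice $\{x_1=s\}$ on which the restriction $\alpha_s$ has norm at most $\|\alpha\|/M$. Let $\pi$ be the projection onto this slice. Put $\beta_1(\{x\}\times\sigma):=\alpha([s,x]\times\sigma)$, and put $\beta_1:=0$ on the cells parallel to $e_1$. Then $\delta\beta_1=\alpha-\pi^*\alpha_s$ and $\|\beta_1\|\le M\|\alpha\|$. By induction, $\alpha_s=\delta\beta_2$ with $\|\beta_2\|\le(d-1)\|\alpha\|$. The cochain $\beta:=\beta_1+\pi^*\beta_2$ proves the claim.

Now extend $a$ by reflections to a cocycle $a'$ on $[-N,2N]^n$, so that $\|a'\|\le3^n\|a\|$. Write $a'=\delta\beta$ with $\|\beta\|\le CN\|a\|$. For $r=0,\dots,N-1$, let $\beta^r$ be equal to $\beta$ on the cells of $Q_r:=[-r,N+r]^n$ and to $0$ on all other cells of $\Z^n$. Then $\delta\beta^r=a'$ on the cells of $Q_r$. On any other cell, $\delta\beta^r$ involves only values of $\beta$ on $\partial Q_r$. These boundaries are disjoint, so
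\[
\sum_r\|\delta\beta^r\|\le N\|a'\|+2n\|\beta\|\le CN\|a\|.
\]
One of the cocycles $\delta\beta^r$ is therefore the required extension.
\end{proof}

\section{Final results}

\subsection{Real and integral fillings}

\begin{lem}\label{Lfill}
Let $G$ be a $k$-form of finite mass on $O$, where either $O=\R^n$ and $G$ has compact support, or $O=Q$ and $1/\eps\ge2$ is an integer. Suppose that $dG=[t]$ in $O$ for an integer cochain $t$ on $\cK_\eps$. Then there is a finitely supported integer $k$-cochain $\ell$ on $\cK_\eps$ such that $d[\ell]=dG$ in $O$ and $\M([\ell])\le C\M(G)$.
\end{lem}
\begin{proof}
We consider only the cells of $\cK_\eps$ contained in $O$, since the duals of the others do not meet $O$. Let $\eta$ be a mollifier supported in $(-\eps/4,\eps/4)^n$. For $z$ in this cube put $f_z(\sigma):=\int_{\sigma+z}G*\eta$.

A displacement smaller than $\eps/2$ in each coordinate does not change the intersection numbers between the $(k+1)$-cells and their duals. So Stokes' theorem gives
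\[
\delta f_z(\tau)=\int_{\tau+z}[t]*\eta=t(\tau).
\]
By Fubini's theorem, the average of $\|f_z\|$ over $z$ is at most $C\eps^{-m}\M(G)$. Fix $z$ such that $f:=f_z$ satisfies this bound.

The reduction of $f$ modulo $\Z$ is a $\T$-valued cocycle. By Theorem \ref{Tlift}, preceded by Lemma \ref{Lext} if $O=Q$, it has a real cocycle lift $\tilde a$ with $\|\tilde a\|\le C\|f\|$. Then $\ell:=f-\tilde a$ is integer valued and $\delta\ell=t$. The conclusion follows from \eqref{dual}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
We may assume that $T:=\partial R\neq0$. By the deformation theorem, $T=P+\partial S''$, where $P$ is an integer cellular chain of $\eps\Z^n$ and $S''$ is integral. By \eqref{def}, $\M(S'')\le\M(R)$ for small $\eps$. Write $R-S''=T_G$. Since $\partial T_G=P$, Lemma \ref{Lfill} applies to $G$, and $S:=T_{[\ell]}+S''$ has the required properties. For the last assertion, take for $R$ an integral filling of $\nu T$ divided by $\nu$.
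\end{proof}

\subsection{Approximation up to the boundary}

\begin{lem}\label{Lglob}
Every $F\in\Omega^k_{p,\Z}(D)$ is a strong $L^p$-limit of forms $F_j\in\Omega^k_{p,R}(D)$. These can be chosen with $dF_j=[t_j]$ in $D$, where $t_j$ is an integer cochain on $\cK_{\eps_j}$ and the $\eps_j$ are decreasing powers of $\frac12$.
\end{lem}
\begin{proof}
Let $h:D\to Q$ be a bi-Lipschitz homeomorphism, and extend it to a Lipschitz map $h:\R^n\to\overline Q$. By Lemma \ref{Lpull}, $G:=(h|_D^{-1})^*F$ belongs to $\Omega^k_{p,\Z}(Q)$. Let $q$ be the centre of $Q$. For $0<\lambda<1$ and $|z|<(1-\lambda)/2$, put $A_{\lambda,z}(y):=q+\lambda(y-q)+z$. This map sends $\overline Q$ into $Q$.

Fix a ball $U\supset\overline D$. By Lemma \ref{Lpull}, for a.e.\ $z$ the form $(A_{\lambda,z}\circ h)^*G$ belongs to $\Omega^k_{p,\Z}(U)$. As $\lambda\to1$ we have $A_{\lambda,z}^*G\to G$ in $L^p(Q)$, and so these forms converge to $F$ in $L^p(D)$. It is therefore enough to approximate in $L^p(D)$ an element of $\Omega^k_{p,\Z}(U)$. If $p<(k+1)/k$, this is Proposition \ref{Papprox}(2). Otherwise the element is closed by Proposition \ref{Papprox}(1), and we mollify it.
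\end{proof}

\subsection{The decomposition theorem}

\begin{proof}[Proof of Theorem \ref{T2}]
The functional $d\varphi\mapsto T_F(d\varphi)$ has norm $N(F)$. By the Hahn--Banach theorem, $N(F)$ is the least mass of a current $R$ in $D$ with $\partial R=\partial T_F$. This gives the lower bound for $\M(L)$. Let $R$ be such a minimizer. We construct an integer rectifiable $L_0$ with $\partial L_0=\partial T_F$ and $\M(L_0)\le C_D\M(R)$. We may assume that $R\ne0$.

The current $R$ is the sum of $T_F$ and a cycle of finite mass, so it is a locally flat chain. Bi-Lipschitz homeomorphisms act on such currents. They commute with $\partial$, preserve integer rectifiability, and change masses by bounded factors \cite[4.1.14, 4.1.30]{Fed}. By Lemma \ref{Lpull} they also preserve integer fluxes. So we may assume that $D=Q$.

Write $R=T_G$. Take $F_j$ as in Lemma \ref{Lglob}, with $\|F_j-F\|_{L^1}\le2^{-j}\M(R)$ for $j\ge1$. Put
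\[
G_0:=G+F_1-F,\qquad G_j:=F_{j+1}-F_j\quad(j\ge1).
\]
Then $dG_0=dF_1$ and $\sum_j\M(G_j)\le C\M(R)$. The grids $\eps_j\Z^n$ are nested, so $dG_j$ is given by an integer cochain on $\cK_{\eps_{j+1}}$. Lemma \ref{Lfill} provides integer cochains $\ell_j$ with $d[\ell_j]=dG_j$ in $Q$ and $\M([\ell_j])\le C\M(G_j)$. The series $L_0:=\sum_jT_{[\ell_j]}$ converges in mass in $Q$. Its sum is therefore integer rectifiable, and
\[
\partial L_0=\lim_j\partial T_{F_j}=\partial T_F,\qquad\M(L_0)\le C\M(R).
\]

Finally, we return to $D$ and take a minimizing sequence $L_i$ of integer rectifiable currents with boundary $\partial T_F$. The differences $L_i-L_0$ are integer rectifiable cycles of bounded mass. By the compactness theorem for integral currents \cite[4.2.17]{Fed}, applied locally, a subsequence of $L_i$ converges weakly to an integer rectifiable current $L$ with the same boundary. By lower semicontinuity of the mass, $L$ is a minimizer. We put $Z:=T_F-L$.
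\end{proof}

\subsection{Characterization of the closure}

\begin{proof}[Proof of Theorem \ref{T1}]
The implication $(1)\Rightarrow(2)$ is Lemma \ref{Lglob}, and $(2)\Rightarrow(3)$ follows from Lemma \ref{Lrect}. Since $D$ is bounded, weak convergence in $L^p$ implies weak convergence in $L^1$, so $(3)\Rightarrow(1)$ follows from Proposition \ref{Pweak}. Theorem \ref{T2} gives $(1)\Rightarrow(4)$, and Lemma \ref{Lrect} gives $(4)\Rightarrow(1)$.

If $p\ge(k+1)/k$, then (1) implies $dF=0$ by Proposition \ref{Papprox}(1). Conversely, $dF=0$ implies (4) with $L=0$.
\end{proof}

\begin{thebibliography}{GLPS88}

\bibitem[AM23]{AM} G.~Alberti and A.~Marchese, \emph{On the structure of flat chains with finite mass}, arXiv:2311.06099.

\bibitem[BCL86]{BCL} H.~Brezis, J.-M.~Coron and E.~H.~Lieb, \emph{Harmonic maps with defects}, Comm. Math. Phys. 107 (1986), 649--705.

\bibitem[Bro86]{Open} J.~E.~Brothers (ed.), \emph{Some open problems in geometric measure theory and its applications suggested by participants of the 1984 AMS summer institute}, Proc. Sympos. Pure Math. 44 (1986), 441--464.

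\bibitem[Can20]{Can} R.~Caniato, \emph{The strong $L^p$-closure of vector fields with finitely many integer singularities on $B^3$}, arXiv:2009.01050.

\bibitem[CG22]{CG} R.~Caniato and F.~Gaia, \emph{Weak and strong $L^p$-limits of vector fields with finitely many integer singularities in dimension $n$}, arXiv:2210.04730.

\bibitem[DI03]{DI} J.~D\'avila and R.~Ignat, \emph{Lifting of BV functions with values in $S^1$}, C. R. Math. Acad. Sci. Paris 337 (2003), 159--164.

\bibitem[Fed69]{Fed} H.~Federer, \emph{Geometric measure theory}, Springer, 1969.

\bibitem[Fed74]{Fed74} H.~Federer, \emph{Real flat chains, cochains and variational problems}, Indiana Univ. Math. J. 24 (1974/75), 351--407.

\bibitem[GLPS88]{GLPS} F.~Golse, P.-L.~Lions, B.~Perthame and R.~Sentis, \emph{Regularity of the moments of the solution of a transport equation}, J. Funct. Anal. 76 (1988), 110--125.

\bibitem[KR08]{KR} T.~Kessel and T.~Rivi\`ere, \emph{Singular bundles with bounded $L^2$-curvatures}, Boll. Unione Mat. Ital. (9) 1 (2008), 881--901.

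\bibitem[Mor84]{Mor} F.~Morgan, \emph{Area-minimizing currents bounded by higher multiples of curves}, Rend. Circ. Mat. Palermo (2) 33 (1984), 37--46.

\bibitem[PR11]{PR} M.~Petrache and T.~Rivi\`ere, \emph{Weak closure of singular abelian $L^p$-bundles in $3$ dimensions}, Geom. Funct. Anal. 21 (2011), 1419--1442.

\bibitem[PR18]{PR2} M.~Petrache and T.~Rivi\`ere, \emph{The space of weak connections in high dimensions}, arXiv:1812.04432.

\bibitem[Whi84]{Wh84} B.~White, \emph{The least area bounded by multiples of a curve}, Proc. Amer. Math. Soc. 90 (1984), 230--232.

\bibitem[Whi99]{Wh99} B.~White, \emph{The deformation theorem for flat chains}, Acta Math. 183 (1999), 255--271.

\bibitem[You63]{LCY} L.~C.~Young, \emph{Some extremal questions for simplicial complexes V. The relative area of a Klein bottle}, Rend. Circ. Mat. Palermo (2) 12 (1963), 257--274.

\bibitem[You18]{You} R.~Young, \emph{Quantitative nonorientability of embedded cycles}, Geom. Funct. Anal. 28 (2018), 123--178; arXiv:1312.0966.

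\end{thebibliography}
\end{document}
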